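\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{thm}

\begin{document}

\title{Non-reduced Orders of Bounded Cohen--Macaulay Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

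\begin{abstract}
Let $\Lambda$ be a module-finite algebra over a complete discrete valuation ring whose residue field is algebraically closed and uncountable. We do not assume that $\Lambda$ is commutative or that its generic fibre is semisimple. We prove that $\Lambda$ has bounded Cohen--Macaulay type if and only if it has countable Cohen--Macaulay type. Otherwise $\Lambda$ has, for infinitely many $r$, uncountably many indecomposable maximal Cohen--Macaulay modules of rank $r$. The same dichotomy holds for all finitely generated modules, with the number of generators in place of the rank.
\end{abstract}

\maketitle

Let $V$ be a complete discrete valuation ring, of equal or mixed characteristic, with uniformizer $t$, fraction field $K$ and residue field $k$. \emph{Throughout, $k$ is algebraically closed and uncountable.} Let $\Lambda$ be a module-finite $V$-algebra. Its maximal Cohen--Macaulay (MCM) modules are the $\Lambda$-modules that are free of finite rank over $V$. One says that $\Lambda$ has finite, respectively countable, CM type if the indecomposable ones fall into finitely, respectively countably, many isomorphism classes. It has bounded CM type if their ranks are bounded.

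When $\Lambda_K=K\otimes_V\Lambda$ is not semisimple, bounded type need not be finite type. Leuschke and Wiegand \cite{LW} determined the complete commutative equicharacteristic CM local rings of dimension one for which this happens. There are three, and each has countable type by \cite{BGS}. This agreement of bounded with countable type is obtained by comparing lists, and there are no lists for noncommutative $\Lambda$. Here we prove that the two conditions always agree, and that unbounded type is strongly unbounded (Theorem~\ref{main}). This is a second Brauer--Thrall theorem for curve singularities that need not be isolated.

For finite-dimensional algebras the second Brauer--Thrall theorem is due to Bautista \cite{Bau} and Bongartz \cite{Bon85}; see \cite{Bon} for its history, and \cite{HY} for the question of countable type for orders. A theorem of that kind treats the truncations modulo $t^n$ one at a time. Our problem is to find a bound independent of $n$. In \S1 we bound the indecomposables of a vector space problem by the length of its strings. In \S2 we treat a single matrix over a finite extension of $K$. In \S3 we show that only boundedly many elementary divisors of an indecomposable matrix can follow a gap, and we use this to bound the strings. Orders are treated in \S4. We do not treat other residue fields or Krull dimension greater than one.

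\section{Vector space problems}

A \emph{category} will be additive and $V$-linear, with split idempotents and finitely generated Hom modules. Thus the Krull--Schmidt theorem holds in it. It is \emph{finite} if it has finitely many indecomposables up to isomorphism.

A \emph{matrix problem} is a bimodule $E$ over two finite categories $\cA,\cB$, with finitely generated values. Its representations are the elements $x\in E(X,Y)$. A morphism $x\to x'$ is a pair $(g,h)$ with $hx=x'g$. The \emph{size} of $x$ is the total number of indecomposable summands of $X$ and $Y$.

We call $E$ \emph{sparse} if each $E/t^nE$ has only countably many isomorphism classes of representations. This passes to subquotients of $E$ (by Artin--Rees) and to full subcategories, and it persists when morphisms are added. We call a class of representations or modules \emph{eventually countable} if, for some $n$, it has only countably many indecomposables of size, or rank, greater than $n$.

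We need two results from the literature.

\begin{prop}[\cite{PS}]\label{AR}
If $E$ has finite length, its representations (the prinjective modules over a triangular Artin algebra) have sink maps, source maps and almost split sequences.
\end{prop}

\begin{prop}[Ovsienko; {\cite[\S1.0]{Ringel}}]\label{ovs}
Let $q$ be an integral unit form that is positive on all non-zero vectors with non-negative integer entries. If $d$ is such a vector and $q(d)=1$, then the entries of $d$ are at most $6$.
\end{prop}

The next argument is a variant of Smal\o's \cite{Sm}.

\begin{lemma}\label{smalo}
An eventually countable matrix problem is sparse.
\end{lemma}

\begin{proof}
Any lift of an indecomposable representation of $E/t^nE$ is indecomposable, so we may assume that $E$ has finite length. Each Auslander--Reiten component is countable, and only countably many of them contain an object of large size. Every indecomposable has size one or receives a non-zero map from an object of size one. By the Harada--Sai lemma, each remaining component therefore contains one of the finitely many objects of size one.
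\end{proof}

A \emph{vector space problem} is a functor $G$ from a finite category $\cA$ to finite-dimensional $k$-spaces. Its representations are the linear maps $x:GX\to U$. We also allow finitely many functors $G_h$, with maps $G_hX\to U_h$. Factoring out the annihilator of $G$ loses only some indecomposables of size one, so we take $G$ faithful. Put
$$C^0=\End X\times\textstyle\prod\End U_h,\qquad C^1=\bigoplus\Hom(G_hX,U_h).$$
The Tits form $q=\dim C^0-\dim C^1$ is a quadratic form in the multiplicities of the summands of $X$ and the dimensions of the $U_h$. The map $\delta_x:C^0\to C^1$, $(\varphi,\psi)\mapsto\psi x-x\varphi$, has kernel $\End x$, so $q\le\dim\End x$. If the problem is sparse, the units of $C^0$ have finitely many orbits on $C^1$. Hence $q>0$ on non-zero dimension vectors.

Let $G$ be a single sparse functor. For indecomposable $X$ the $\End X$-module $GX$ is uniserial, since a semisimple subquotient of length two would give a zero of its Tits form. Fix a basis of $GX$ adapted to the composition series, and call its members the \emph{slots} of $X$. Write $x\ge y$ if some morphism carries the slot $x$ to the slot $y$. This is a partial order, and the matrix of a morphism is supported on pairs $(x,y)$ with $x\ge y$.

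A \emph{string} of length $r$ is a sequence of indecomposables $X_1,\dots,X_r$, each with two distinct slots $a_i,b_i$, such that $b_i$ and $a_{i+1}$ are incomparable for $i<r$. It is \emph{closed} if $b_r$ and $a_1$ are incomparable too.

\begin{thm}\label{vst}
There is a function $f$ with the following properties for every sparse vector space problem.
\begin{enumerate}
\item No object occurs more than six times in a string. For each string there is an indecomposable representation involving exactly the objects that occur in it.
\item If no string is longer than $\ell$, every indecomposable representation has size at most $f(\ell)$.
\end{enumerate}
In particular, a sparse vector space problem has finite type.
\end{thm}

The last assertion goes back to Nazarova and Roiter \cite{NR}. Since we need the uniform bound (2), we prove the theorem from the beginning. Lemmas~\ref{dynkin} and \ref{classes} are close to the analysis of Roiter and Sergeichuk \cite{RS}, and the following device adapts the cleaving diagrams of \cite{BGRS}.

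A \emph{splitting} of $\cA$ is a partition of the pairs $x\ge y$ into \emph{classes}, each consisting of pairs from one object to one object, such that the part of a morphism supported on a class is again a morphism. Given a splitting, an \emph{unfolding} $\Sigma$ consists of finitely many copies of indecomposables and a partition of their slots into \emph{hubs}. We require two things.
\begin{itemize}
\item No hub contains two copies of one slot.
\item For objects $X,Y$ of $\Sigma$ and a class from $X$ to $Y$, either each pair of the class lies within a hub (the class is \emph{present}), or none does.
\end{itemize}
The morphisms of $\Sigma$ are those supported on present classes. The slots in a hub $h$ span a functor $G_h$, so $\Sigma$ is a vector space problem. Its \emph{graph} has the objects and hubs as vertices and the slots as edges. Forgetting the hubs \emph{pushes down} representations of $\Sigma$ to representations of $G$.

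\begin{lemma}\label{unfold}
Every unfolding is sparse. Let $x$ be a representation of $\Sigma$ with $\End x=k$. In any decomposition of its push-down, some summand involves all the objects that occur.
\end{lemma}

\begin{proof}
The spaces $C^0,C^1$ of a push-down split into the parts $C^0_\Sigma,C^1_\Sigma$ that preserve hubs and the off-diagonal parts, and $\delta_x$ respects this. Hence $\delta_xC^0\cap C^1_\Sigma=\delta_xC^0_\Sigma$. Stabilizers are unit groups of algebras, so they are smooth, and the images of $\delta_x$ are the tangent spaces of the orbits. As in \cite{Ri}, each orbit in $C^1$ therefore meets $C^1_\Sigma$ in finitely many $\Sigma$-orbits.

For the second assertion, the hub-preserving part of each idempotent of the decomposition is an endomorphism of $x$, so it is a scalar. These scalars add up to $1$, and a non-zero one gives the required summand.
\end{proof}

Call an object with three slots a \emph{triple}.

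\begin{lemma}\label{dynkin}
An object has at most three slots, any two slots of triples are comparable, and there is no closed string. Moreover, Theorem~\ref{vst}(1) holds.
\end{lemma}

\begin{proof}
Add to $\cA$ all matrix units $(x,y)$ with $x>y$. The result is split by these single pairs and the diagonals of the objects. Any grouping of slots into hubs of pairwise incomparable slots is then an unfolding. Its Tits form is that of its graph, so the graph contains no Euclidean diagram. Excluding $\tilde D_4$, $\tilde D_6$ and $\tilde A_n$ gives the first sentence.

In particular no $(X_i,a_i,b_i)$ is repeated in a string, so no object occurs seven times. Finally, a string gives a graph containing a line through all its objects. Apply Lemma~\ref{unfold} to the thin representation of that line.
\end{proof}

A pair $x>y$ is \emph{strong} if its matrix unit belongs to $\cA$, and \emph{weak} otherwise. Since $GX$ and its dual are uniserial, if $(x',y')$ is strong, $x\ge x'$ and $y'\ge y$, then $(x,y)$ is strong.

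\begin{lemma}\label{classes}
Let $X,Y$ be indecomposable, possibly equal. The weak pairs from $X$ to $Y$, if there are any, number two or three. They match their sources with their targets bijectively and in order, and any two of them are the support of a morphism.
\end{lemma}

\begin{proof}
Number slots downwards. Some $\tau\in\rad\End X$ has all its entries $(x_i,x_{i+1})$ non-zero. So either all pairs within $X$ are strong, or $X$ is a triple with $\rad\End X=k\tau+k\tau^2$. In the second case call $X$ \emph{special}. This settles $X=Y$.

Let $X\ne Y$. Call $x\ge y$ a \emph{corner} if $x$ is the lowest slot of $X$ above $y$ and $y$ is the highest slot of $Y$ below $x$. Corners match sources with targets in order. If there is only one corner, Nakayama's lemma shows that all pairs from $X$ to $Y$ are strong.

(a) Suppose $x_1>y_1>x_2>y_2>x_3>y_3$. We claim that the entries of morphisms at the three corners $(x_i,y_i)$ span at least a plane in $k^3$. If not, keep only $X,Y$ and add all other matrix units $z>z'$. The unfolding with hubs $\{x_i,y_i\}$ then has $q(1,\dots,1)=3+3-6=0$, which is impossible.

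(b) Suppose $X,Y$ are both special. We claim that there is at most one corner. If $x_i>y>x_{i+1}$, some composite $X\to Y\to X$ has a non-zero entry $(x_i,x_{i+1})$. As $X$ is special, the other such entry is non-zero too, so both gaps of $X$ contain slots of $Y$. Now two corners give $x>y>\tilde x>\tilde y$ by Lemma~\ref{dynkin}. Hence the six slots alternate, say as in (a). Choose $\psi:Y\to X$ non-zero at $(y_1,x_2)$ and $(y_2,x_3)$. Considering $\psi\varphi$ and $\varphi\psi$, we see that the three corner entries of any $\varphi:X\to Y$ vanish together. This contradicts (a).

(c) We show that a pair $(x,y)$ which is not a corner is strong. By (b) and transposition we may assume that $X$ is not special. The claim is clear if a lower slot of $X$ is above $y$, or if $Y$ is not special. Otherwise let $y'>y$ be the highest slot of $Y$ below $x$. Choose $\varphi$ with $\varphi(x)=y'$, and let $\tau$ belong to $Y$ as above. Then $\tau\varphi$ kills the slots below $x$, and its entries on slots above $x$ lie at pairs already known to be strong. Subtracting these leaves the map $x\mapsto\tau(y')$, and it follows that $(x,y)$ is strong.

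Thus the weak pairs are corners. The space of morphisms supported on them projects non-trivially to each of them and contains no matrix unit. With (a), this gives the assertion.
\end{proof}

From now on we split $\cA$ itself. The classes are the diagonals, the single strong pairs, and for each $X,Y$ the \emph{weak class} of all weak pairs from $X$ to $Y$. We record one consequence. Suppose $(x,y)$ and $(x',y)$ are weak and $x>x'$. Then $(x,x')$ is weak. Let $(\tilde x',\tilde y)$ be another pair in the class of $(x',y)$. Writing $\sim$ for ``lies in the same class as'', we have
\begin{equation}\label{compose}
(\tilde x,\tilde x')\sim(x,x')\quad\text{and}\quad(\tilde x,\tilde y)\sim(x,y)\quad\text{for some slot }\tilde x.
\end{equation}
To see this, take a morphism supported on the class of $(x,x')$ and non-zero at that pair. Follow it by one supported on $(x',y)$ and $(\tilde x',\tilde y)$. The composite is non-zero at $(x,y)$, so it has a second entry in the class of $(x,y)$, necessarily with target $\tilde y$.

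Let $\Sigma$ be an unfolding. A \emph{cocycle} is a function $\gamma$ from its slots to $\mathbb Q$ such that $\gamma(x)-\gamma(y)$ is constant on each present class. It is a \emph{coboundary} if it is a function of the object plus a function of the hub. Two slots of $Y$ are \emph{tied} if they are targets of one present weak class. Let $c(Y)$ be the number of classes of the equivalence relation that this generates.

\begin{lemma}\label{cocycles}
The space of cocycles has dimension at least $\sum_Yc(Y)$.
\end{lemma}

\begin{proof}
A \emph{side} is a pair $\beta=(y,\tilde y)$ of slots of one object, with $y>\tilde y$. Write $\alpha\to\beta$ if a present weak class matches the side $\alpha$ with $\beta$. The cocycle equations say that the differences of $\gamma$ along $\alpha$ and $\beta$ agree whenever $\alpha\to\beta$.

Suppose that distinct sides $\alpha=(x,\tilde x)$ and $\alpha'=(x',\tilde x')$ both point to $\beta$. Then $x,x'$ are distinct and share a hub, and so do $\tilde x,\tilde x'$. These two pairs are not both incomparable, as there is no closed string. Hence \eqref{compose} gives $\alpha\to\alpha'$ or $\alpha'\to\alpha$. By descending induction on the upper slot of $\beta$, it is therefore enough to impose one equation for each side that receives an arrow.

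If a class with three pairs arrives at a triple $Y$, take all three equations from it; they have rank at most two. If none does, we claim that at most two sides of $Y$ receive arrows. Otherwise we have three classes, any two sharing exactly one target. The two sources of such a target are incomparable by \eqref{compose}, and we obtain a closed string. So each $Y$ contributes at most $\dim GY-c(Y)$ independent equations.
\end{proof}

\begin{lemma}\label{bricks}
Suppose no string is longer than $\ell$, and $\End X=k$ for all objects $X$ of $\Sigma$. Then the size of a representation of $\Sigma$ with endomorphism ring $k$ is bounded in terms of $\ell$ alone.
\end{lemma}

\begin{proof}
Its dimension vector $d$ has $q(d)=1$, so its entries are at most $6$. Discard the objects that do not occur. Since $q(d+e_h)>0$, each hub $h$ has at most $2d_h+1\le13$ slots. Thus each variable of $q$ is linked to at most $39$ others. Let $\lambda$ be the minimum of $q$ on the non-negative real unit vectors. We have $\lambda\|d\|^2\le1$, so it suffices to bound $\lambda$ away from zero.

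Take a minimizing vector $z$ with minimal support $J$. Then $q|_J$ is connected, and $z$ is an eigenvector for its least eigenvalue, which is $\lambda$. Since $q$ is positive on non-zero non-negative rational vectors, $\lambda>0$. So $q|_J$ is a positive definite unit form, and the $e_j$, $j\in J$, are a basis of roots in an irreducible root lattice. There are finitely many possibilities with $|J|\le8$. Otherwise the type is $A$ or $D$, and $e_j=\pm\varepsilon_a\pm\varepsilon_b$ for orthonormal vectors $\varepsilon_a$.

Regard the $e_j$ as edges. They form a tree of bounded valence, together with at most one further edge. After changing signs, the tree edges have the form $\varepsilon_b-\varepsilon_a$ and the further edge has the form $\varepsilon_a+\varepsilon_b$. Put $w=\sum z_je_j=\sum w_a\varepsilon_a$, so that $\sum w_a^2=2\lambda$. If $e_j$ has coefficient $+1$ at $a$, then
$$z_j\le|w_a|+\sum z_{j'},$$
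where the sum is over the tree edges $e_{j'}=\varepsilon_b-\varepsilon_a$. Suppose the tree has no directed path with $2\ell+4$ edges. Iterating this inequality and summing squares then gives $1\le C(\ell)\lambda$, as desired.

In such a path, consecutive roots would have inner product $-1$ and the others would be orthogonal. So hubs and objects would alternate. Successive objects would have no morphisms between them, and hence incomparable slots in the hub between them. This would be a string longer than $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vst}(2)]
Let $M$ be indecomposable of size greater than one. Consider the unfoldings $\Sigma$ having a representation $\tilde M$ that involves all their objects and pushes down to $M$. Choose one with as many objects and hubs as possible. Its graph is connected.

We claim that every cocycle $\gamma$ is a coboundary. We may take $\gamma$ integral. It grades $\Sigma$, and the resulting action of $k^*$ on $C^1_\Sigma$ preserves each of the finitely many orbits. So the stabilizer of $\tilde M$ in the semidirect product contains a one-parameter subgroup lying over $s\mapsto s^n$, for some $n>0$. This grades $\tilde M$. Thus $\tilde M$ comes from an unfolding with objects $(X,i)$, $i\in\mathbb Z$, in which the slot $x$ of $(X,i)$ lies in the hub $(h(x),i+n\gamma(x))$. By maximality each object and each hub of $\Sigma$ is used just once. Hence $n\gamma$ is a coboundary.

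Let $n_0$ be the number of hubs and $n_1$ the number of objects. The coboundaries have dimension $n_0+n_1-1$, so Lemma~\ref{cocycles} gives
\begin{equation}\label{euler}
\textstyle\sum_Y(c(Y)-1)\le n_0-1.
\end{equation}
We use this in place of the separation condition of \cite{BL} to show that every indecomposable representation of $\Sigma$ is preprojective.

The indecomposable projectives are $P_h=(0\to k)$ for the hubs and $P_Y=(GY\xrightarrow{1}GY)$ for the objects. The sink map of $P_h$ is zero. That of $P_Y$ starts at $R_Y=(GX'\to GY)$, where $X'\to Y$ is the sink map of $Y$ in the category of $\Sigma$.

We claim that $R_Y$ has at most $c(Y)$ indecomposable summands. Each summand gives a non-zero hub-preserving idempotent $e$ of $GY$ with $e\rad(X,Y)\subseteq\rad(X,Y)$ for all $X$. Taking $X=Y$ shows that $e$ is triangular. Composing $e$ with a morphism supported on two weak pairs shows that its diagonal entries at tied slots agree. The claim follows.

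Let $\cK$ be the smallest set of indecomposables that contains $N$ whenever it contains all summands of the domain of the sink map of $N$. Call the stage at which $N$ enters $\cK$ its \emph{level}. By induction, if $N'\to N$ is a non-zero non-isomorphism of indecomposables and $N\in\cK$, then $N'\in\cK$ has lower level. So $\End N=k$. Also, $N$ is supported on the unfolding $\Sigma_0$ formed by all hubs and the objects $Y$ with $P_Y\in\cK$. By Lemma~\ref{bricks} the sizes in $\cK$ are bounded in terms of $\ell$, and $\cK$ is finite. It remains to show that $\cK$ contains every indecomposable.

Let $C$ be a connected component of $\Sigma_0$. Suppose a member of $\cK$ supported on $C$ maps non-trivially to an indecomposable outside $\cK$. Factoring through source maps, we find an irreducible map $N\to N'$ with $N\in\cK$ supported on $C$ and $N'\notin\cK$. Choose one with $N$ of least level. If $N'$ were not projective, its Auslander--Reiten translate would have lower level than $N$, and would map irreducibly to a middle term outside $\cK$. Therefore $N'=P_Y$ with $Y\notin\Sigma_0$, and $N$ is a summand of $R_Y$.

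Suppose $\Sigma_0\ne\Sigma$, and let $\Sigma_0$ have $m$ components. Each contains a hub $h$ adjacent to some $Y\notin\Sigma_0$, so the last paragraph applies to $P_h\to P_Y$. For $Y\notin\Sigma_0$, at most $c(Y)-1$ summands of $R_Y$ lie in $\cK$. Hence
$$m\le\textstyle\sum_{Y\notin\Sigma_0}(c(Y)-1).$$
On the other hand, build $\Sigma_0$ from its hubs by adding the objects in order of level. Adding $Y$ joins at most $c(Y)$ components, namely those supporting the summands of $R_Y$. Hence
$$m\ge n_0-\textstyle\sum_{Y\in\Sigma_0}(c(Y)-1).$$
These inequalities contradict \eqref{euler}. So all projectives lie in $\cK$, and the last paragraph shows that no indecomposable lies outside $\cK$.
\end{proof}

By duality the theorem applies equally to representations $W\to HN$ of a functor $H$. Other problems reduce to these by the following lemma, a form of the reduction used in \cite{NR} and \cite{GR}.

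\begin{lemma}\label{bond}
Let $H$ be a functor from a category $\cC$ to finite-dimensional $k$-spaces, $B$ a subfunctor, and $u$ an indecomposable with $Bu\ne Hu$. Consider the pairs $(N,W)$ with $W\subseteq HN$ and $W\cap BN=0$. Assume that for each such pair every linear map $W\to Hu$ is induced by a morphism $N\to u$. Let $\bar H$ be $H$ modulo the subfunctor generated by $Hu$. Then $(N,W)\mapsto(W\to\bar HN)$ is an additive bijection on isomorphism classes, if summands $(u,0)$ are ignored on both sides. A representation $W\to\bar HN$ comes from a pair on $N\oplus u^{\dim W}$.
\end{lemma}

\begin{proof}
Lift $W\to\bar HN$ to $HN$, and add a map $W\to H(u^{\dim W})$ that is injective modulo $B$. This proves surjectivity and the last assertion.

Suppose two pairs $x,x':W\to HN$ agree in $\bar HN$. Then $x'-x=H(g)y$ for some $y:W\to H(u^s)$ and $g:u^s\to N$. By hypothesis $y$ is induced by a morphism $N\to u^s$, both from $x$ and from $x'$. Triangular automorphisms of $N\oplus u^s$ now give $(x,0)\cong(x,y)\cong(x',y)\cong(x',0)$.
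\end{proof}

Let $E$ be a matrix problem and $E_0\cong k$ a simple sub-bimodule, supported at $(X_0,Y_0)$. Apart from summands with $Y=0$, a representation is determined by $Y$ and the submodule $U\subseteq E(-,Y)$ that it generates. Let $\cC$ be the opposite of the category of such pairs $N=(Y,\bar U)$ for $E/E_0$. Let $\tilde U\subseteq E(-,Y)$ be the preimage of $\bar U$, and $S$ the simple $\cA$-module at $X_0$. Put
\begin{equation}\label{step}
HN=\Hom(\tilde U,S),\qquad BN=\Hom(\bar U,S),\qquad u=(Y_0,0).
\end{equation}
The submodules $U$ with image $\bar U$ correspond, by $W=\Hom(\tilde U/U,S)$, to the subspaces $W$ with $W\cap BN=0$. We have $Hu=k$, and the maps $Y_0\to Y$ induce all functionals on $HN/BN\subseteq E_0(X_0,Y)^*$. So Lemma~\ref{bond} applies. Induction on the length of $E$ gives:

\begin{cor}\label{finitelength}
A sparse matrix problem of finite length has finite type.\qed
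\end{cor}

\section{Flags and a single matrix}

Let $L$ be a finite extension of $K$, with valuation ring $O$ and uniformizer $\pi$. Let $G$ be a functor from a category $\cS$, not necessarily finite, to finite-dimensional $L$-spaces. Vectors $v\in GN$ and $v'\in GN'$ on indecomposables are \emph{comparable} if a morphism carries one to the other.

We say that $G$ has \emph{few flags} if the following holds for each $Y$, each $\End Y$-stable $O$-lattice $\cG$ spanning $GY$, and each $n$. The flags of subspaces of $GY$, intersected with $\cG$ and reduced modulo $\pi^n\cG$, fall into countably many $\Aut Y$-orbits. The same then holds for flags in the span of any stable lattice.

\begin{lemma}\label{few}
Suppose $G$ has few flags, and let $N$ be indecomposable.
\begin{enumerate}
\item Every finitely generated $\End N$-submodule of $GN$ is an $O$-module.
\item $\dim_LGN\le2$.
\item Restrict $G$ to finitely many indecomposables. Let $\Phi$ be a quotient, killed by $\pi$, of a finitely generated subfunctor. If $\Phi=\Phi_1\oplus\Phi_2$ with $\Phi_1,\Phi_2\neq0$, then both have length one.
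\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cG\ne O\cG$ be a counterexample. Then $O\ne V$, so $O/\pi^2O=k[\pi]/(\pi^2)$. Take the largest $n\geq 1$ with $\cG+\pi^nO\cG=O\cG$, and put $\cG'=\pi^{n-1}O\cG$. Enlarge $(\cG+\pi^{n+1}O\cG)\cap\cG'$ to a maximal $\End N$-submodule of $\cG'$. We obtain an $\End N$-linear map $\delta:\cG'\to k$ that kills $\pi^2\cG'$ but not $\pi\cG'$. Put $p(v)=\delta(\pi v)$, and choose $w$ with $p(w)=1$ and $\delta(w)=0$.

For $A\in M_6(k)$, lift $A$ to $V$ and consider the flag in $G(N^6)$ spanned successively by the vectors $w\otimes e_j+\pi w\otimes Ae_j$. The maps $p,\delta:\cG'^6\to k^6$ are equivariant for $\Aut N^6\to\mathrm{GL}_6(k)$. Now $p$ carries our flag to the standard flag $(k^i)$, and $\delta\equiv Ap$ modulo $k^i$ on its $i$th member. Hence the Borel group has countably many orbits on $M_6(k)/\fb$, where $\fb$ is the space of upper triangular matrices.

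This space is dual to the space $\fn$ of strictly upper triangular matrices. Following an example of Zalesskii, let $\fn'\subset\fn$ be spanned by all matrix units except $e_{23}$ and $e_{45}$. Then $\fn'/\fn'^2$ has dimension $8$, and the Borel group acts on it through a group of dimension $7$. Its dual is a subquotient of $M_6(k)/\fb$, a contradiction.

(2), (3) Let $\Phi$ be a quotient of a lattice functor $\cG$ and be killed by $\pi$. Every flag in $\Phi Y$ comes from a flag in $GY$: lift a basis to part of a basis of $\cG Y$. So the variety of complete flags in $\Phi Y$ has dimension at most that of the image of $\Aut Y$. Let $Y$ contain each of the given indecomposables $m$ times, and compare coefficients of $m^2$. For $\Phi=\cG/\pi\cG$ on $N$ alone, of dimension $s$, we get $s^2/2\le1+s(s-1)/2$. Thus $s\le2$. In (3), with lengths $s_1,s_2$, we get $(s_1+s_2)^2\le s_1(s_1+1)+s_2(s_2+1)$. Thus $s_1=s_2=1$.
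\end{proof}

Let $\cS_r$ be the category of objects $Y$ with a chain $0=W_0\subseteq W_1\subseteq\dots\subseteq W_r\subseteq GY$. Vectors on such an object will mean vectors in $GY/W_r$. If $G$ has few flags, so has this functor on $\cS_r$. Indeed, by Artin--Rees, an automorphism of $Y$ that nearly preserves the chain is close to one that preserves it.

\begin{lemma}\label{jump}
Suppose $G$ has few flags. Let $P,P'\in\cS_r$ be indecomposable, and suppose that for some $a$ we have $W_{a-1}\ne W_a$ in $P$ and $W_{a-1}=W_a$ in $P'$. Then every vector $v$ on $P$ is comparable with every vector $v'$ on $P'$.
\end{lemma}

\begin{proof}
Suppose not. Repeating $W_{a-1}$, or repeating $W_a$, turns $P$ into two non-isomorphic objects $P_1,P_2$ of $\cS_{r+1}$. Both operations turn $P'$ into the same object, still called $P'$. The morphisms between $P_i$ and $P'$, in either direction, are those between $P$ and $P'$.

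On these three objects let $\cG$ be the subfunctor generated by the two copies of $v$, and $\cG'$ the one generated by $v'$. Both are $O$-stable, and
$$\frac{\cG+\cG'}{(\cG\cap\cG')+\pi\cG+\pi\cG'}=\frac{\cG}{(\cG\cap\cG')+\pi\cG}\oplus\frac{\cG'}{(\cG\cap\cG')+\pi\cG'}.$$
The second summand is non-zero, since $v'\notin\cG P'$.

Let $Y$ underlie $P$, and let $Q$ be the image in $GY/W_r$ of a spanning $\End Y$-stable lattice. Write $\cG'P$ for $\cG'P_1=\cG'P_2$. As $v\notin\cG'P$, there is a largest $n$ with $v\in\cG'P+\pi^nQ$. Then $\cG P_i\subseteq\cG'P+\pi^nQ$, so $v\notin\cG'P+\pi\cG P_i$. The first summand is therefore non-zero at both $P_1$ and $P_2$. This contradicts Lemma~\ref{few}(3).
\end{proof}

Now let $F$ and $G$ be non-zero functors to $L$-spaces, on two categories. We consider representations $y\in\Hom_L(FC,GY)=(FC)^*\otimes_LGY$. Call this problem \emph{sparse} if $\Aut C\times\Aut Y$ always has countably many orbits on the quotient of this space by any spanning stable $V$-lattice.

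\begin{prop}\label{single}
If $\Hom_L(F,G)$ is sparse, then $F^*$ and $G$ have few flags, and every indecomposable representation has size at most $6$.
\end{prop}

\begin{proof}
Choose $C$ with $FC\ne0$, a spanning stable $O$-lattice $Q\subset FC$, and a functional $u$ mapping $Q$ onto $O$. Given a flag in $GY$, which we may refine, let $w_1,\dots,w_r$ be an adapted basis of a stable lattice $\cG$. On $C^r$ put $y=\sum\pi^{in}u_i\otimes w_i$, where $u_i$ is $u$ on the $i$th copy. The image of
$$\cG\cap\pi^{-in}\bigl(y(Q^r)+\pi^{(r+1)n}\cG\bigr)$$
in $\cG/\pi^n\cG$ is spanned by $w_1,\dots,w_i$. Hence $G$ has few flags, and by symmetry so has $F^*$.

Call a functor \emph{thin} if it has dimension at most one on indecomposables and all its vectors are comparable. Suppose $G$ is not thin. Then for some $Y$ a stable $O$-lattice in $GY$ has a two-dimensional subquotient, killed by $\pi$, on which $\Aut Y$ acts through a group of dimension at most two. To see this, either take an indecomposable $Y$ with $\dim GY=2$, or take the top of the subfunctor generated by two incomparable vectors. If $F^*$ were not thin either, the tensor product of two such subquotients would have dimension $4$, with a group of dimension at most $3$ acting on it. So we may assume that $F^*$ is thin.

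Let $y$ be indecomposable of size greater than one, and fix a spanning stable lattice $\cG\subset GY$. Write $C=\bigoplus_{a=1}^mC_a$ with $C_a$ indecomposable, and $y=\sum u_a\otimes v_a$ with $u_a\in(FC_a)^*$ and $v_a$ primitive in $\cG$. One of the $u_a$, say $u_1$, maps to all the others. By Lemma~\ref{few}(1) it maps to their $O$-multiples too. We can therefore move $v_2,\dots,v_m$ into a complement of $Ov_1$. Continuing, we arrange that $v_1,\dots,v_m$ is part of a basis of $\cG$ and that $u_a$ maps to $u_b$ for $a<b$.

Automorphisms of $C$ now replace the $v_a$ by any other basis adapted to the flag $W_a\cap\cG$, where $W_a=Lv_1+\dots+Lv_a$. So a decomposition of $(Y,W_\bullet)\in\cS_m$ would decompose $y$.

We show by induction on $a$ that each indecomposable summand of $(Y,W_1,\dots,W_a)$ contains at most two indecomposable summands of $Y$. Decompose $(Y,W_1,\dots,W_{a-1})$, and let $v^{(j)}$ be the components of $v_a$. By triangular automorphisms we may assume that no non-zero $v^{(j)}$ lies in the subfunctor generated by the others. The number of non-zero components is then the length of the top of the subfunctor they generate. That top is killed by $\pi$, by Lemma~\ref{few}(1), so its length is at most two by Lemma~\ref{few}(3). If it is two, Lemma~\ref{jump} shows that both summands have zero flags, since each index is a jump for just one summand. This completes the induction.

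Thus $Y$ has at most two indecomposable summands, and $m\le\dim GY\le4$.
\end{proof}

\section{Matrix problems over a discrete valuation ring}

In this section $E$ is a sparse matrix problem. We first determine its generic fibre.

\begin{lemma}\label{generic}
There are a finite set $\Theta$, finite extensions $L_\sigma$ of $K$ for $\sigma\in\Theta$, and non-zero functors $F_\sigma$ on $\cA$ and $G_\sigma$ on $\cB$ to $L_\sigma$-spaces, such that
$$E_K=\textstyle\bigoplus_\sigma\Hom_{L_\sigma}(F_\sigma,G_\sigma).$$
Moreover, $\End(X)_K\to\prod\End_{L_\sigma}(F_\sigma X)$ and $\End(Y)_K\to\prod\End_{L_\sigma}(G_\sigma Y)$ are onto for all $X,Y$.
\end{lemma}

\begin{proof}
We may assume that $E$ is torsion-free and is a faithful bimodule over orders $A\subset A_K$ and $B\subset B_K$. Choose a maximal order in $A_K/\rad A_K$ containing the image of $A$, and adjoin to $A$ lifts of finitely many generators of it. The result is module-finite, since the radical is nilpotent. Do the same for $B$, and replace $E$ by the bimodule it generates. The new problem is sparse, since a multiple of the new bimodule lies in the old one.

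Finite-dimensional division algebras over $K$ are commutative, as $k$ is algebraically closed. So for an indecomposable object $X$ the algebra $\End(X)_K$ is now local, with a residue field $L_X$, and $\End X$ maps onto the valuation ring of $L_X$. Distinct indecomposables remain non-isomorphic over $K$.

For indecomposable $X,Y$ the bimodule $E(X,Y)$ has no semisimple subquotient of length two, so it is uniserial. Hence $E(X,Y)_K$ is zero or simple. In the second case it is a compositum of $L_X$ and $L_Y$. Fix $X$, and put $L=L_X$ and $G=E(X,-)_K$. By Proposition~\ref{single}, $G$ has few flags. We claim that $\sum_Y\dim_LGY\le1$.

Suppose not. We will find an indecomposable $P\in\cS_1$, with $W_1$ a line and with non-zero vectors, and an indecomposable $Y$ with $GY\ne0$, such that all morphisms $P\to(Y,0)$ act as zero. If $\dim GY\ge2$, take $P=(Y,\text{a line})$; this works because $\End Y$ acts by multiplications in a field. Otherwise $GY_1$ and $GY$ are one-dimensional for some $Y_1\ne Y$. Composites $Y\to Y_1\to Y$ act as zero, so we may assume that all morphisms $Y_1\to Y$ do. Choose $0\neq v\in GY$, and $v_1\in GY_1$ outside the finitely generated module of images of $v$. Then take $P=(Y_1\oplus Y,L(v_1,v))$.

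In either case, take $0\ne v\in GY$ and a vector on $P$ that is not an image of $v$. They are incomparable, contrary to Lemma~\ref{jump}. This proves the claim.

By the claim and its transpose, the relation $E(X,Y)_K\ne0$ is a partial matching, and $E(X,Y)_K=L_X=L_Y$ on matched pairs. Take for $F_\sigma,G_\sigma$ the corresponding simple modules.
\end{proof}

Choose functorial lattices $F_\sigma^\circ,G_\sigma^\circ$ over the valuation rings $O_\sigma$, so that $E$ maps into $E^\circ=\bigoplus\Hom_{O_\sigma}(F^\circ_\sigma,G^\circ_\sigma)$. Write $x^\circ$ for the image of $x$. The \emph{depths} of $x$ are the valuations of the non-zero elementary divisors of $x^\circ$, counted with multiplicity, where $t$ has valuation $1$. For $X,Y$ put
$$R=\End X\times\End Y,\qquad R^\circ=\textstyle\prod_\sigma\bigl(\End F^\circ_\sigma X\times\End G^\circ_\sigma Y\bigr).$$
By Lemma~\ref{generic} there are positive integers $b,c$, independent of $X$ and $Y$, with the following properties.
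\begin{itemize}
\item A sub-bimodule $E_1\subseteq E$ maps isomorphically onto $t^cE^\circ$. We identify the two.
\item Every element of $t^bR^\circ$ lifts to an element of $tR$ that carries $E$ into $E_1$. We call this a \emph{small lift}.
\end{itemize}

\begin{lemma}\label{determined}
There are only finitely many isomorphism classes of representations of given size with all depths at most a given number $a$. In particular, $E$ has countable type.
\end{lemma}

\begin{proof}
Suppose two of them are congruent modulo $t^nE$, where $n$ is large in terms of $a$. Gaussian elimination carries $x^\circ$ to $x'^\circ$ by an element of $1+t^bR^\circ$. Using a small lift, we carry $x$ to an element that differs from $x'$ by a member of $E_1$ with image zero. So $x\cong x'$. Now apply Corollary~\ref{finitelength} to $E/t^nE$.
\end{proof}

Let $\Ker_\sigma x$ and $\Cok_\sigma x$ be the kernel and cokernel of $x:F_\sigma X\to G_\sigma Y$. For $\Theta'\subseteq\Theta$, let $\cD(\Theta')$ be the category of pairs $(x,y)$ with
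$$y\in\textstyle\bigoplus_{\sigma\in\Theta'}\Hom_{L_\sigma}(\Ker_\sigma x,\Cok_\sigma x).$$
Its morphisms are the morphisms of the $x$'s that commute with the $y$'s. In suitable bases $x^\circ$ is block diagonal, with a generically invertible block $x_{00}$ and a zero block. We regard $y$ as a matrix in the position of the zero block, which has index $1$.

\begin{prop}\label{deep}
If $(x,y)\in\cD(\Theta)$ is indecomposable, then $x$ has at most $6^{|\Theta|}$ indecomposable summands, and $y$ has total rank at most $C_0=2|\Theta|6^{|\Theta|}$.
\end{prop}

\begin{proof}
Let $N=(x,y)\in\cD(\Theta')$ and $\sigma\notin\Theta'$, and put $T=\Hom_{L_\sigma}(\Ker_\sigma x,\Cok_\sigma x)$. We claim that $\Aut N$ has countably many orbits on $T$ modulo any spanning stable lattice.

Take an uncountable bounded subset of $T$. For $z$ in it and $m$ large, $x+t^m(y+z)$ is a representation of $E$. Two of these, for $z\ne z'$, are isomorphic modulo $t^{3m}E$, say by $(g,h)$. Then $hx\equiv xg$, and the $(1,1)$ block gives $h_{11}(y+z)\equiv(y+z')g_{11}$. Both congruences hold modulo $t^{m-c'}$, with $c'$ independent of $m$. Thus $(g,h)$ nearly satisfies the linear equations defining $\End N$. By Artin--Rees it is close to an automorphism of $N$, which carries $z$ close to $z'$. Since $m$ is arbitrary, the claim follows.

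If $N$ is indecomposable, then $T=0$. Otherwise $\Aut N$, which acts by conjugation, would act trivially on the top of a cyclic sub-bimodule of $T$, contrary to the claim. So the indecomposables of $\cD(\Theta')$ with $\Ker_\sigma\ne0$ are distinct from those with $\Cok_\sigma\ne0$. On these two subcategories $\Hom(\Ker_\sigma,\Cok_\sigma)$ is sparse in the sense of \S2.

By Proposition~\ref{single}, an indecomposable of $\cD(\Theta'\cup\{\sigma\})$ has at most $6$ indecomposable summands in $\cD(\Theta')$. This gives the first assertion. By Lemma~\ref{few}(2), $\dim\Cok_\sigma\le2$ on indecomposables of $\cD(\emptyset)$, and this gives the second.
\end{proof}

\begin{cor}\label{gap}
Let $x$ be indecomposable, with no depth in $[a,a+b)$ for some $a\ge c$. Then at most $C_0$ of its depths exceed $a$.
\end{cor}

\begin{proof}
Diagonalize $x^\circ$, and let $y\in E_1$ consist of the entries of depth at least $a+b$. Put $x'=x-y$, and let $x_{00}$ be its non-zero block. By Proposition~\ref{deep} it suffices to show that $(x',y)$ is indecomposable.

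Let $(g,h)$ be an idempotent of $(x',y)$. Its image in $R^\circ$ has $g_{01}=0$ and $h_{10}=0$. Replace these blocks by
$$g_{01}=x_{00}^{-1}h_{01}y,\qquad h_{10}=y\,g_{10}\,x_{00}^{-1}.$$
The result commutes with $x^\circ$. Because of the gap, the correction lies in $t^bR^\circ$. Add a small lift of it to $(g,h)$. The commutator with $x$ then lies in $E_1$ and has image zero, so it vanishes. Thus $(g,h)$ is congruent modulo $tR$ to an element of the local ring $\End x$, and must be $0$ or $1$.
\end{proof}

\begin{thm}\label{matrix}
A sparse matrix problem has countable type, and there is a bound on the sizes of its indecomposable representations.
\end{thm}

\begin{proof}
Countability is Lemma~\ref{determined}. For the bound we use induction on the length of the torsion of $E$. If $E$ is torsion-free, then $\End x=\End(0,x)$, and Proposition~\ref{deep} applies to $(0,x)$.

Otherwise choose a simple sub-bimodule $E_0$, and form $\cC$ and $\bar H$ from \eqref{step}. The indecomposables of $\cC$ have bounded size by induction, so each has at most $s$ depths, for some $s$. The depths of a representation of $E$ are those of the underlying object of $\cC$. Although $\cC$ need not be finite, the restriction of $\bar H$ to any finite subcategory is sparse. We show that the lengths of the strings of $\bar H$ are bounded.

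Put $r=6(C_0+1)$ and $a_j=c+jb$ for $0\le j\le sr+1$. Call an indecomposable of $\cC$ \emph{shallow} if all its depths are less than $a_{sr+1}$. By Lemma~\ref{determined} for $E/E_0$ there are finitely many of these, and each occurs at most six times in a string. So every sufficiently long string contains a substring of length $r$ with no shallow object.

The objects of such a substring have at most $sr$ depths in all. Hence one of the $sr+1$ intervals $[a_j,a_{j+1})$ contains none of them. By Theorem~\ref{vst}(1) and Lemma~\ref{bond}, some indecomposable representation $x$ of $E$ involves exactly these objects and possibly $u$, which has no depths. There are at least $C_0+1$ distinct objects in the substring, and each contributes a depth beyond the gap. This contradicts Corollary~\ref{gap}.

So no string is longer than some $\ell$. Every representation of $\bar H$ lives on a finite subcategory. By Theorem~\ref{vst}(2), the indecomposable ones have size at most $f(\ell)$. Lemma~\ref{bond} now bounds $Y$ for every indecomposable $x\in E(X,Y)$. This bounds $X$ too, because $V$ is a principal ideal domain and so a submodule of $E(-,Y)$ needs boundedly many generators.
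\end{proof}

\section{Bounded and countable type for orders}

We begin with the reduced case. The passage to a hereditary order is that of \cite{GRe} and \cite{RR}.

\begin{lemma}\label{reduced}
Let $\Lambda$ be an order in a semisimple $K$-algebra. If its MCM modules are eventually countable, then $\Lambda$ has finite CM type.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is basic. In each simple $\Lambda_K$-module choose a maximal periodic chain of lattices stable under $\Lambda$ and the valuation ring of the centre. The stabilizer $\Gamma$ of these chains is a hereditary order with $\rad\Lambda\subseteq\rad\Gamma$. The hypothesis passes to every order between $\Lambda$ and $\Gamma$.

Suppose first that $\rad\Gamma\subseteq\Lambda$. An MCM module $M$ is determined by the inclusion $M/\rad Y\subseteq Y/\rad Y$, where $Y=\Gamma M$. This is a representation of a matrix problem over the semisimple algebras $\Lambda/\rad\Gamma$ and $\Gamma/\rad\Gamma$. Every indecomposable representation of size greater than one arises in this way. So Lemma~\ref{smalo} and Corollary~\ref{finitelength} apply.

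In general, refine the powers of $\rad\Gamma$ to a composition series of $\Lambda$-bimodules, and add $\Lambda$ to each term. By induction along the resulting finite chain of orders, we may assume that $\Lambda'=\Lambda+Vj$ has finite CM type. Here $\Lambda'/\Lambda\cong k$, the element $j=eje'$ lies in $\rad\Lambda'$, the idempotents $e,e'$ are primitive, and
$$j\rad\Lambda'+(\rad\Lambda')j\subseteq\rad\Lambda.$$
Let $S$ be the simple module at $e$, and let $\cC$ be the opposite of the category of MCM $\Lambda'$-modules. Put $HN=\Hom_\Lambda(N,S)$, let $BN$ consist of the maps that kill $jN$, and put $u=\Lambda'e'$. The $\Lambda$-submodules $M\subseteq N$ with $\Lambda'M=N$ correspond, by $W=\Hom(N/M,S)$, to the subspaces $W\subseteq HN$ with $W\cap BN=0$.

An element of $Hu$ is given by its value at $j$ and, if $e=e'$, its value at $e$. Since $W$ restricts injectively to $jN$, every functional on $W$ has the form $\varphi\mapsto\varphi(jn)$ with $n\in e'N$. If $e=e'$, adding an element of $jN$ to $n$ leaves this functional unchanged and alters $\varphi\mapsto\varphi(n)$ arbitrarily. So every linear map $W\to Hu$ is induced by a homomorphism $u\to N$. Lemmas~\ref{bond} and \ref{smalo} and Theorem~\ref{vst} finish the proof.
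\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $\Lambda$ be a module-finite algebra over a complete discrete valuation ring with uncountable algebraically closed residue field. Exactly one of the following holds.
\begin{enumerate}
\item $\Lambda$ has bounded CM type and countable CM type, and $(\rad\Lambda_K)^2=0$.
\item For infinitely many $r$, there are uncountably many pairwise non-isomorphic indecomposable MCM $\Lambda$-modules of rank $r$.
\end{enumerate}
In particular, $\Lambda$ has bounded CM type if and only if it has countable CM type.
\end{thm}

\begin{proof}
We may assume that $\Lambda$ is torsion-free. Suppose (2) fails, so that the MCM modules are eventually countable. Put $I=\Lambda\cap\rad\Lambda_K$. For an MCM module $M$ let $M'=(0:_MI)$, so that $M'_K=\soc M_K$. Then $M$ has a functorial extension class in $\Ext^1_\Lambda(M/M',M')$.

Let $\cA$ be a finite category of MCM modules, and suppose that each indecomposable $X$ in it has $X_K\cong W/\soc W$ for some $\Lambda_K$-module $W$. Let $\cB$ be a finite category of MCM $\Lambda/I$-modules that contains a lattice $Y_X$ in each of these socles. We claim that the matrix problem $E=\Ext^1_\Lambda$ on $\cA,\cB$ is sparse.

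Taking direct sums and clearing denominators, we find for each $X\in\cA$ a class $\eta\in E(X,Y_X)$ whose middle term $M$ has $M'=Y_X$. Let $\xi\in E(X,Y)$ be indecomposable modulo $t^n$. The class $(\xi,t^n\eta)\in E(X,Y\oplus Y_X)$ has a middle term $M$ with $M'=Y\oplus Y_X$. So it is the direct sum of the classes of the indecomposable summands of $M$. Modulo $t^n$, one of these classes has $\xi$ as a direct summand. The corresponding module has rank at least the size of $\xi$, and any one module accounts for only finitely many $\xi$ modulo $t^n$. Thus $E/t^nE$ is eventually countable, and Lemma~\ref{smalo} proves the claim.

Suppose $I^2\ne0$. Then there is a $\Lambda_K$-module $W$ of Loewy length three with simple top and simple socle $S$. Let $T$ be a simple submodule of $W/S$. Let $\cA$ be generated by lattices in $W/S$ and $T$, and $\cB$ by a lattice in $S$. The claim applies. In Lemma~\ref{generic} there is then a single $\sigma$, and $F_\sigma$ is a simple module over $\End(W/S\oplus T)$. But $\Ext^1(-,S)$ is non-zero on both of the non-isomorphic indecomposables $W/S$ and $T$, a contradiction. Hence $I^2=0$.

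By Lemma~\ref{reduced}, the category $\cB$ of all MCM $\Lambda/I$-modules is finite. Let $\cA\subseteq\cB$ consist of the summands of the modules $M/M'$. The claim applies to these categories as well, so Theorem~\ref{matrix} applies to $E$. An indecomposable MCM module is the middle term of its class, and that class is an indecomposable representation of $E$. This proves (1).
\end{proof}

The same alternative holds for all finitely generated modules. Their lengths are unbounded already for $\Lambda=V$, so the appropriate measure is the number of generators.

\begin{cor}
Let $\Lambda$ be as in Theorem~\ref{main}. The following are equivalent.
\begin{enumerate}
\item There is a bound on the number of generators of the indecomposable finitely generated $\Lambda$-modules.
\item There are only countably many such modules up to isomorphism.
\item Each $\Lambda/t^n\Lambda$ has finite representation type.
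\end{enumerate}
If these conditions fail, then for infinitely many $r$ there are uncountably many indecomposable modules requiring exactly $r$ generators.
\end{cor}

\begin{proof}
Let $E(P,Q)$ be the radical maps between finitely generated projective modules. Minimal presentations identify the indecomposable modules with the indecomposable representations of $E$ having $Q\ne0$. The size is bounded above and below by constant multiples of the number of generators.

If the modules are eventually countable, in particular if (1) or (2) holds, then $E$ is sparse by Lemma~\ref{smalo}. It is sparse under (3) as well, since $t^{n+1}\Lambda\subseteq t^n\rad\Lambda$. Conversely, if $E$ is sparse, then (1) and (2) follow from Theorem~\ref{matrix}, and (3) follows from Corollary~\ref{finitelength}.
\end{proof}

\end{document}
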